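# The maximum of the Fourier transform of the divisors of a typical integer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tau(n,t)=\sum_{d\mid n}d^{it}$. We show that for almost all $n$ the maximum of $|\tau(n,t)|$ over a compact interval in $(0,\infty)$ is $(\ln n)^{0.65238\ldots+o(1)}$, so that Hall's upper bound of 1975 is sharp. In fact we determine the maximum up to a factor $(\ln\ln n)^{o(1)}$. The power of $\ln\ln n$ is given by the persistence exponent of a Brownian motion above a frozen Brownian wall. We reach the same precision on intervals of length $(\ln n)^\theta$, where this power is different, and we deduce Erdős–Kac laws in both settings.

## 1 Introduction and main results

### 1.1 Imaginary powers of divisors

For $n\in\mathbb N$ and $t\in\mathbb R$ let
$$\tau(n,t)=\sum_{d\mid n}d^{it}=\prod_{p^\nu\|n}\big(1+p^{it}+\dots+p^{i\nu t}\big).$$
This is the Fourier transform of the set $\{\ln d:d\mid n\}$, and it is a basic tool in the study of the distribution of divisors [HT]. For almost all $n$ one has $\tau(n,0)=(\ln n)^{\ln2+o(1)}$. At a fixed $t\ne0$ the terms $\ln|1+p^{it}|$ cancel, and $|\tau(n,t)|\le(\ln n)^{o(1)}$.

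The maximum over an interval is harder to find. Hall [H] (see also [HT, Chapter 3]) proved that for a compact interval $I\subset(0,\infty)$ and almost all $n$,
$$\max_{t\in I}|\tau(n,t)|\le(\ln n)^{\mu_0+o(1)},\qquad\mu_0=0.65238\ldots\tag{1.1}$$
As far as we know, it has remained open whether $\mu_0$ is the true exponent.

### 1.2 The prime factors as a random environment

The numbers $\ln\ln p$, $p\mid n$, resemble a Poisson process of rate one, and the factor $1+p^{it}$ varies in $t$ on the scale $1/\ln p$. Thus $\ln|\tau(n,\cdot)|$ resembles a branching random walk whose steps occur at random times, common to all branches. We freeze these times and treat them as an environment.

There is no actual branching property. A single prime determines the phases $p^{it}$ for all $t$, and two points are correlated whenever their ratio is close to a rational number.

### 1.3 Summary of results

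1. Equality holds in (1.1), and the logarithm of the maximum has a three-term expansion (Theorem 1.1).
2. A similar expansion holds on intervals of length $(\ln n)^\theta$. Its third coefficient is discontinuous at $\theta=0$ (Theorem 1.2).
3. In both cases the fluctuations are Gaussian, of order $\sqrt{\ln\ln n}$ (Corollary 1.3).

### 1.4 Further notation

Let $n$ be uniformly distributed on the integers in $[1,x]$, and put
$$L=\ln\ln x,\qquad\lambda=\ln L.$$
We write $\omega(n)$ and $\Omega(n)$ for the number of prime factors without and with multiplicity. Fix a compact interval $I\subset(0,\infty)$ of positive length. For $\theta\ge0$ let $T=(\ln x)^\theta$ and
$$M_\theta(n)=\ln\max_{t\in I}|\tau(n,Tt)|.$$

Give $\mathbb T=\mathbb R/2\pi\mathbb Z$ its uniform probability measure, and for $z\geq 0$ let
$$\Lambda(z)=\ln\int_{\mathbb T}|1+e^{iu}|^z\,du=\ln\frac{\Gamma(1+z)}{\Gamma(1+z/2)^2}.$$
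This function is strictly convex, with $\Lambda(0)=\Lambda'(0)=0$ and $\Lambda'<\ln 2$. The function $z\Lambda'(z)-\Lambda(z)$ increases from $0$ to $\infty$. Hence there is a unique $\beta_\theta$ with
$$\beta_\theta\Lambda'(\beta_\theta)-\Lambda(\beta_\theta)=1+\theta,\tag{1.2}$$
and $\beta_\theta>1$. Set
$$\mu_\theta=\frac{1+\theta+\Lambda(\beta_\theta)}{\beta_\theta},\qquad\sigma_\theta=\frac{\Lambda(\beta_\theta)}{\beta_\theta},\qquad v=\beta_0\sqrt{\Lambda''(\beta_0)}.$$
Numerically, $\beta_0\approx11.746$, $\sigma_0\approx0.567$ and $1/v\approx1.48$.

Finally, let $\gamma(\rho)$ be the exponent of Mallein and Miłoś [MM1]. For independent Brownian motions $B$ and $\tilde B$, it is defined by
$$\mathbb P\big(1+B_u\ge\rho\tilde B_u\ \ \forall u\le m\ \big|\ \tilde B\big)=m^{-\gamma(\rho)+o(1)},$$
and $\gamma(\rho)>1/2$ for $\rho\ne0$; see Appendix A. We put
$$\kappa_0=\tfrac12+2\gamma(1/v)>\tfrac32,\qquad\kappa_\theta=\tfrac12\quad(\theta>0).$$

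### 1.5 Fixed and long intervals

**Theorem 1.1.** As $x\to\infty$,
$$M_0(n)=\frac{L}{\beta_0}+\sigma_0\,\omega(n)-\frac{\kappa_0}{\beta_0}\ln L+o_{\mathbb P}(\ln L).$$

Equivalently, on a set of integers of density one,
$$\max_{t\in I}|\tau(n,t)|=(\ln n)^{1/\beta_0}\,e^{\sigma_0\omega(n)}\,(\ln\ln n)^{-\kappa_0/\beta_0+o(1)}.$$

**Theorem 1.2.** For fixed $\theta>0$, as $x\to\infty$,
$$M_\theta(n)=\frac{(1+\theta)L}{\beta_\theta}+\sigma_\theta\,\omega(n)-\frac1{2\beta_\theta}\ln L+o_{\mathbb P}(\ln L).$$

Both theorems give $M_\theta(n)-\mu_\theta L=\sigma_\theta(\omega(n)-L)+O_{\mathbb P}(\ln L)$. By the Erdős–Kac theorem, $(\omega(n)-L)/\sqrt L$ is asymptotically standard normal. This yields the following.

**Corollary 1.3.** For every $\theta\ge0$, the variable $(M_\theta(n)-\mu_\theta L)/(\sigma_\theta\sqrt L)$ converges in distribution to a standard Gaussian. In particular, equality holds in (1.1) for almost all $n$.

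### 1.6 Discussion and previous results

The closest earlier results concern random permutations. Cook and Zeitouni [CZ] showed that the characteristic polynomial of a uniform $N\times N$ permutation matrix has maximum $N^{\mu_0+o(1)}$ on the unit circle. Our environment is modelled on their conditioning on the coarse cycle structure. Cook and Gu [CG] found the next term for a field with Poisson frequencies, independent uniform phases and a smooth kernel. Lu [Lu] found it for permutations.

Theorem 1.1 is the arithmetic counterpart of Lu's expansion and has the same constants. We share with [Lu] the use of a coarse barrier and of a weighted second moment whose ratio tends to one. The results for permutations do not transfer directly, because they concern integer frequencies, whereas $p^{it}$ depends on the exact value of $\ln p$. Theorem 1.2 has no counterpart for permutations, whose field is periodic.

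The scheme of tilting in a frozen environment, and then taking two moments of the paths that respect an environment-dependent barrier, comes from branching processes in random media; see Mallein and Miłoś [MM2], Černý and Drewitz [CD], and Drewitz and Schmitz [DS]. That $\frac12+2\gamma$ replaces Bramson's $\frac32$ [B] was discovered in [MM2]. Our Lemma 3.2 is a variant of the excursion estimates in [MM2, Lu]. A jump of the correction on long intervals is known for a random model of the zeta function [ADH].

Two devices keep the proof short. First, we compare the phases with uniform ones by a Lindeberg replacement performed *after* tilting, so that the singularity of $\ln|1+e^{iu}|$ disappears. Second, a single Diophantine parameter controls all rational resonances of a pair of points. We do not use (1.1), and we do not address the finer behaviour of the error terms.

### 1.7 Notational conventions

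From now on $\theta\ge0$ and $\varepsilon\in(0,1)$ are fixed and $x$ is large. We drop the index $\theta$ and write $\Lambda_*=\Lambda(\beta)$. We fix compact intervals $I\subset I'\subset I''\subset(0,\infty)$, each in the interior of the next. Constants may depend on these data unless stated otherwise. The abbreviation *whp* means with probability tending to one, and $o_{\mathbb P}$ and $O_{\mathbb P}$ refer to convergence in probability and tightness.

## 2 Some technical tools

### 2.1 Connection to a Poisson process

Let
$$a=\begin{cases}\lceil\varepsilon\lambda\rceil,&\theta=0,\\\lceil3\lambda\rceil,&\theta>0,\end{cases}\qquad a'=\lfloor L-\tfrac12\ln\lambda\rfloor,\qquad x'=\exp(e^{a'}).$$
Then
$$\sqrt\lambda\le\frac{\ln x}{\ln x'}\le e\sqrt\lambda.\tag{2.1}$$
Write $n=n_0n_1n_2$, where the prime factors of $n_0$, $n_1$ and $n_2$ satisfy $\ln\ln p\le a$, $a<\ln\ln p\le a'$ and $\ln\ln p>a'$, respectively.

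The *environment* is a Poisson process of rate one on $\mathbb R$. Put $s_0=\theta L+a$. Let $s_1<s_2<\cdots$ be the points to the right of $s_0$, and let $N$ be the number of them below $\theta L+a'$. The gaps of the process are i.i.d. exponential variables, whether they are read rightwards from $s_0$ or leftwards from $\theta L+a'$.

Let $\mathcal P_k=\{p:k<\ln\ln p\le k+1\}$. Given the environment, choose independent primes $p_1,\dots,p_N$, where $p_j$ is drawn from $\mathcal P_{\lfloor s_j-\theta L\rfloor}$ with probability proportional to $1/p$. The frequencies $\xi_j=T\ln p_j$ satisfy $e^{s_j-1}\le\xi_j\le e^{s_j+1}$.

**Lemma 2.1.** The environment and the $p_j$ can be constructed jointly with $n$, and independently of $n_0$, so that whp $n_1$ is squarefree and equals $p_1\cdots p_N$.

*Proof.* We use Kubilius' theorem [K]: if $\ln x/\ln x'\to\infty$, then the exponents in $n$ of the primes $p\le x'$ are within total variation distance $o(1)$ of independent variables $Z_p$ with $\mathbb P(Z_p\ge\nu)=p^{-\nu}$.

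For $\ln\ln p>a$, replacing $Z_p$ by a Poisson variable of mean $1/p$ costs $\sum O(p^{-2})=o(1)$. The same sum bounds the probability that $n_1$ is not squarefree. By Mertens' theorem $\sum_{p\in\mathcal P_k}1/p=1+O(e^{-k})$, so normalizing the means to have sum one on each $\mathcal P_k$ costs $O(e^{-a})$. The resulting variables have the law of the multiplicities in $p_1,\dots,p_N$. ∎

Put $K_0=\lceil\lambda^2\rceil$ and $K_1=\lceil\lambda^3\rceil$. Whp the environment has the following properties.

- **(E1)** $|N-L|\le L^{2/3}$ and $|s_N-(1+\theta)L|\le\sqrt\lambda$.
- **(E2)** $s_j\ge j/2$ for all $j$.
- **(E3)** No unit interval contains more than $5\lambda/\ln\lambda$ of the points $s_1,\dots,s_N$.
- **(E4)** $s_{K_0+1}+K_1/2\le s_{K_1}\le s_0+2K_1$.

Indeed, (E1) and (E4) follow from Chebyshev's inequality. Property (E2) follows from the strong law and $s_0\to\infty$. Property (E3) follows from $\mathbb P(\mathrm{Poi}(1)\ge m)\le1/m!$ and a union bound.

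We assume (E1)–(E4) throughout. We write $P$ and $E$ for probability and expectation given the environment and $n_0$.

**Lemma 2.2.** For $0<|z|\le e^{s_j}$ we have $|Ee^{iz\xi_j}|\ll(|z|e^{s_j})^{-1}$.

*Proof.* Let $k=\lfloor s_j-\theta L\rfloor$. The prime number theorem with error term $O(ue^{-c\sqrt{\ln u}})$ and partial summation give
$$\sum_{p\in\mathcal P_k}p^{-1+izT}=\int_{e^k}^{e^{k+1}}e^{izTu}\frac{du}u+O\big((1+|z|T)\exp(-c'e^{k/2})\big).$$
The integral is $\ll(|z|Te^k)^{-1}\ll(|z|e^{s_j})^{-1}$. By the choice of $a$ we have $e^{k/2}/s_j\to\infty$ uniformly in $j$. Since $|z|T\le e^{2s_j}$, the error is $\ll e^{-2s_j}\le(|z|e^{s_j})^{-1}$. ∎

### 2.2 Change of measure

The function $w(u)=e^{-\Lambda_*}|1+e^{iu}|^\beta$ is a Lipschitz probability density on $\mathbb T$. Under a measure $Q$, let $Y_1,Y_2,\dots$ be independent copies of $\ln w(u)$, where $u$ has density $w$. They have exponential moments near zero and variance $\beta^2\Lambda''(\beta)$. By (1.2) their mean is $1+\theta$. The environment stays frozen under $Q$. Define
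$$V_j=s_j-\sum_{i\le j}Y_i.$$

Let $Y_j(t)=\ln w(t\xi_j)$. For a function $f$ of $(Y_j)$, we write $f(t)$ for its value at $(Y_j(t))$. With $F_j(t)=\prod_{i\le j}(1+e^{it\xi_i})$ we then have
$$W_j(t):=\prod_{i\le j}w(t\xi_i)=e^{-j\Lambda_*}|F_j(t)|^\beta=e^{s_j-V_j(t)}.\tag{2.2}$$
A product that contains a vanishing factor $w(t\xi_j)$ is understood to be zero.

For $t\ne t'$ define
$$r=\ln\frac1{|t-t'|},\qquad g=\ln^+\sup_{\substack{h,h'\in\mathbb Z\\h+h'\ne0}}\frac{\max(|h|,|h'|)^{-3}}{|ht+h't'|},\qquad R=\max(r,g).$$
Thus $r$ is the scale at which the two points separate, and $R$ is a scale beyond which they no longer resonate:
$$|ht+h't'|\ge\max(|h|,|h'|)^{-3}e^{-R}\qquad\text{for all }(h,h')\ne(0,0).\tag{2.3}$$

**Lemma 2.3.** Let $d\in\{1,2\}$ and $t_1,\dots,t_d\in I''$. Put $R=0$ if $d=1$, and $R=R(t_1,t_2)$ if $d=2$. Let $D\subset\{1\le j\le N:s_j\ge R\}$. Let $f:(\mathbb R^D)^d\to\mathbb R$ be bounded by $\alpha$ and $\alpha$-Lipschitz in each real variable. Then
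$$\Big|E\Big[f\big(Y(t_1),\dots,Y(t_d)\big)\prod_{j\in D}\prod_{l\le d}w(t_l\xi_j)\Big]-Q^{\otimes d}[f]\Big|\le\alpha\Big(\prod_{j\in D}(1+\delta_j)-1\Big),$$
where $\delta_j=Ce^{-(s_j-R)/12}$.

*Proof.* Let $\Phi$ be $1$-Lipschitz on $\mathbb T^d$. Its Fejér mean of degree $H$ is uniformly within $O(H^{-1/2})$ of $\Phi$. This mean has $O(H^2)$ non-constant terms, each with a bounded coefficient. Take $H=\lceil e^{(s_j-R)/6}\rceil$. Lemma 2.2 and (2.3) give
$$\Big|E\,\Phi(t_1\xi_j,\dots,t_d\xi_j)-\int_{\mathbb T^d}\Phi\Big|\ll H^{-1/2}+H^5e^{R-s_j}\ll e^{-(s_j-R)/12}.\tag{2.4}$$

Now replace the vectors $(t_l\xi_j)_{l\le d}$, $j\in D$, by independent uniform elements of $\mathbb T^d$, one at a time and in increasing order of $j$. After the last replacement the expectation equals $Q^{\otimes d}[f]$.

The map $y\mapsto yf(\dots,\ln y,\dots)$, extended by zero at $y=0$, is $2\alpha$-Lipschitz. So when the other indices are frozen, the integrand is the product of their weights times an $O(\alpha)$-Lipschitz function of the $j$-th vector. The weight of an index $i$ has mean $1$ after its replacement. Before its replacement it has mean at most $1+\delta_i$, by (2.4). Hence, for $C$ large, the $j$-th replacement costs at most $\alpha\delta_j\prod_{i\in D,\,i>j}(1+\delta_i)$. These costs sum to the stated bound. ∎

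We record two consequences of (E3) and (E4):
$$\prod_{j\in D}(1+\delta_j)-1\ll\lambda e^{-s_0/24}=o(1)\qquad\text{if }R\le s_0/2,\tag{2.5}$$
$$\prod_{j\in D}(1+\delta_j)-1\le e^{-\lambda^2}\qquad\text{if }D\subset(K_1,N]\text{ and }R\le s_{K_0+1}+\lambda^2.\tag{2.6}$$
In particular, $E\prod_{j\in D}w(t\xi_j)\le2$ for all $D$ and all $t\in I''$.

### 2.3 Two-point estimates

Let $\rho_j=E[w(t\xi_j)w(t'\xi_j)]$. Put $\Gamma=e^{g/4}$ if $g>r$, and $\Gamma=1$ otherwise.

**Lemma 2.4.** There is an interval $J\subset I$ with $0<|J|\le1$, independent of $\varepsilon$, with the following properties.

(a) For $r_0,g_0\ge0$,
$$\iint_{J^2}e^{g/4}\,\mathbf 1_{\{r\ge r_0,\ g\ge g_0\}}\,dt\,dt'\ll e^{-r_0-3g_0/4}.$$

(b) Uniformly for $t\ne t'$ in $J$ and $D\subset\{1\le j\le N:s_j>r\}$, we have $\prod_{j\in D}\rho_j\le L^{o(1)}\Gamma$.

*Proof.* (a) Fix $t'-t$. If $g\ge g_0>0$, then $|(h+h')t+h'(t'-t)|\le2H^{-3}e^{-g_0}$ for some $(h,h')$ with $h+h'\ne0$, where $H=\max(|h|,|h'|)$. The set of such $t$ has measure $\ll\sum_{H\ge1}H\cdot H^{-3}e^{-g_0}\ll e^{-g_0}$. Integrate this tail bound against $e^{g/4}$, and then over $|t'-t|\le e^{-r_0}$.

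(b) Choose a trigonometric polynomial $w^+\ge w$ with $(\int w^+)^2\le9/8$, and let $H_0$ be its degree. Take $|J|\le\min I/(2H_0)$. Let $|h|,|h'|\le H_0$. If $h+h'\ne0$, then $|ht+h't'|\ge\min I/2$. If $h=-h'\ne0$, then $|ht+h't'|\ge e^{-r}$. Since $r\ge0$, Lemma 2.2 yields
$$\rho_j\le\tfrac98\big(1+Ce^{r-s_j}\big).$$

We use this bound when $r<s_j\le R$. Such indices exist only if $g>r$, and by (E2) there are at most $2g$ of them. Note that $(9/8)^{2g}\le e^{g/4}$. When $s_j>R$ we use $\rho_j\le1+\delta_j$. By (E3), both $\sum_{s_j>r}e^{r-s_j}$ and $\sum_{s_j>R}\delta_j$ are $O(\lambda/\ln\lambda)$, which proves the claim. ∎

### 2.4 From maxima to integrals

**Lemma 2.5.** There is $c>0$ such that the following holds for all large $\Xi$. Let $F$ be an exponential polynomial with frequencies in $[-\Xi,\Xi]$ and $\sup_{\mathbb R}|F|\le\Xi^2$. If $4\le H\le\max_I|F|$, then
$$\int_{I'}|F|^\beta\,\mathbf 1_{\{|F|\ge cH\}}\ge cH^\beta/\Xi.$$
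The same holds with $(I',I'')$ in place of $(I,I')$.

*Proof.* Let $\varphi$ be a Schwartz function whose Fourier transform equals one on $[-1,1]$. Then $F(t)=\int F(t-u/\Xi)\varphi(u)\,du$. Take $t\in I$ with $|F(t)|\ge H$.

The $u$ with $t-u/\Xi\notin I'$ contribute at most $1\le H/4$, by the decay of $\varphi$. With $c_1=1/(4\|\varphi\|_1)$, the $u$ with $|F(t-u/\Xi)|<c_1H$ contribute at most $H/4$. For the remaining $u$ we have $|F|\le(c_1H)^{1-\beta}|F|^\beta$. Therefore
$$H/2\le\Xi\,\|\varphi\|_\infty(c_1H)^{1-\beta}\int_{I'}|F|^\beta\,\mathbf 1_{\{|F|\ge c_1H\}}.\qquad∎$$

## 3 Barrier estimates in the frozen environment

For $K\in\{K_0,K_1\}$ let
$$\Delta_K=\max(V_K,V_{N-K})-\min_{K\le j\le N-K}V_j.$$
Put
$$\Delta=\begin{cases}\Delta_{K_1},&\theta=0,\\|V_{N-K_1}-V_{K_1}+s_0|,&\theta>0,\end{cases}\qquad\psi=\min\big(1,(\lambda^4+1-\Delta)_+\big).$$
The function $\psi$ depends only on the $Y_j$ with $K_1<j\le N-K_1$.

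Fix a constant $C_0$. Call $\zeta\ge0$ *admissible* if $\zeta\le C_0$ in the case $\theta=0$, and if $\zeta\le C_0\lambda$ in the case $\theta>0$. For such $\zeta$ define the barrier
$$b_j=\begin{cases}s_0/2,&1\le j\le K_0,\\2\zeta+(2\kappa+2)\lambda,&K_0<j<N-K_0,\\\zeta+(\kappa+\varepsilon)\lambda,&N-K_0\le j\le N.\end{cases}$$
Let $A$ be the set of paths $(V_1,\dots,V_N)$ such that
$$V_j\ge b_j\ \text{ for all }j,\qquad V_N\le b_N+\varepsilon\lambda,\qquad V_{K_1}\le s_0+\lambda^4/2.$$
Let $\chi=(1-\operatorname{dist}_\infty(V,A))_+$. Both $\chi$ and $\psi$ are $1$-Lipschitz in each $Y_j$.

Since $w$ is bounded,
$$V_j-V_{j-1}\ge-\ln\max w.\tag{3.1}$$
Suppose that $\chi>0$. Then all $V_j$ are non-negative. By (3.1), also $V_{N-K_1}=O(\lambda^3)$ and $|V_{K_1}-s_0|\le\lambda^4/2+1$. Hence
$$\chi>0\ \Longrightarrow\ \psi=1.\tag{3.2}$$

The last condition in $A$ is harmless. Where it fails, (2.2) and (E4) give $W_{K_1}\le e^{2K_1-\lambda^4/2}$. Consequently
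$$Q\big(V_{K_1}>s_0+\tfrac12\lambda^4\big)+E\big[W_N(t);\,V_{K_1}(t)>s_0+\tfrac12\lambda^4\big]\le e^{-\lambda^2}.\tag{3.3}$$

**Proposition 3.1.** Let $\eta>0$. Whp the environment is such that, for all admissible $\zeta$,
$$L^{-\kappa-\eta}\le Q[\chi]\le Q[\psi]\le L^{-\kappa+\eta}.$$

The middle inequality follows from (3.2). We prove the other two separately for $\theta=0$ and $\theta>0$.

### 3.1 Proof of Proposition 3.1 for fixed intervals

Let $\theta=0$. We need the following excursion estimate, which is proved at the end of this subsection.

**Lemma 3.2.** There is $C_1$ such that, for $K\in\{K_0,K_1\}$,
$$Q(\Delta_K\le C_1\lambda)\ge L^{-\kappa-o_{\mathbb P}(1)},\qquad Q(\Delta_K\le2\lambda^4)\le L^{-\kappa+o_{\mathbb P}(1)}.$$

The second estimate gives the upper bound on $Q[\psi]$. For the lower bound, put $C_2=C_1+2\kappa+4$ and impose three conditions, which concern disjoint blocks of steps.

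1. On $[0,K_0]$, the path stays within $\varepsilon\lambda/4$ of the line from $s_0$ to $C_2\lambda$.
2. $\Delta_{K_0}\le C_1\lambda$.
3. On $[N-K_0,N]$, the path stays within $\varepsilon\lambda/4$ of the line from $V_{N-K_0}$ to $b_N+\varepsilon\lambda/2$.

Conditions 1 and 2 give $V_j\ge(2\kappa+3)\lambda$ on $[K_0,N-K_0]$, and $V_{N-K_0}=O(\lambda)$. Together the three conditions imply all the conditions of $A$ except the last.

Since $\lambda\sim\sqrt{K_0}$, conditions 1 and 3 ask that the diffusively rescaled sums of the $Y_i-1$ stay in tubes of fixed width. By Donsker's theorem for the gaps, the centres of these tubes lie in a compact subset of $C[0,1]$ with probability arbitrarily close to one. This holds simultaneously for all permitted values of $V_{N-K_0}$ and $\zeta$.

By (A3), condition 1 has probability at least $e^{-O_{\mathbb P}(1)}$, and so does condition 3 given the earlier steps. Lemma 3.2 and (3.3) now give $Q[\chi]\ge L^{-\kappa-o_{\mathbb P}(1)}$. ∎

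*Proof of Lemma 3.2.* Let $S$ be the linear interpolation of $j\mapsto s_j-s_0-j$, so that $V_j=s_0+S(j)-\sum_{i\le j}(Y_i-1)$. By (A2) there is a Brownian motion $B$, independent of the environment, with the following property. Outside an event of $Q$-probability $L^{-\kappa-1}$, the sums $\sum_{i\le j}(Y_i-1)$ are within $O(\lambda)$ of $vB_j$ for all $j\le2L$, and $B$ oscillates by at most $\lambda$ on each unit interval of $[0,2L]$.

Put $X=S-vB$ and
$$\tilde\Delta=\max\big(X(K),X(N-K)\big)-\min_{[K,N-K]}X.$$
Outside the exceptional event, $|\Delta_K-\tilde\Delta|=O(\lambda)$. It therefore suffices to bound $Q(\tilde\Delta\le y)$ from above for $y=3\lambda^4$, and $Q(\tilde\Delta\le y+1)$ from below for $y=C\lambda$ with $C$ large.

Let $m=\lfloor L/4\rfloor$ and $\ell=N-2K-2m\sim L/2$. Split $X$ into the pieces
$$X^+(u)=X(K+u)-X(K),\qquad X^-(u)=X(N-K-u)-X(N-K)\qquad(0\le u\le m),$$
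$$X^0(u)=X(K+m+u)-X(K+m)\qquad(0\le u\le\ell).$$
They are independent under $Q$.

The contribution of $S$ to each of $X^\pm$ is, up to sign, a walk with centred exponential steps. By (A2) it is whp within $O(\lambda)$ of a Brownian motion. Hence (A1) gives, for each sign and for both values of $y$,
$$Q\big(\min X^\pm\ge-y\big)\le L^{-\gamma(1/v)+o_{\mathbb P}(1)},$$
$$Q\big(\min X^\pm\ge-y,\ X^\pm(m)\in[\sqrt m,4\sqrt m]\big)\ge L^{-\gamma(1/v)-o_{\mathbb P}(1)}.\tag{3.4}$$

If $\tilde\Delta\le y$, then $\min X^\pm\ge-y$ and $|X^+(m)+X^0(\ell)-X^-(m)|\le y$. Given $X^\pm$, the last event has probability $O(y/\sqrt L)$. This proves the upper bound.

For the lower bound, suppose that both events in (3.4) occur. Require in addition that
$$|X^+(m)+X^0(\ell)-X^-(m)|\le1,\qquad\max_{u\le\ell}\big|X^0(u)-\tfrac u\ell X^0(\ell)\big|\le\sqrt m/2.$$
Then $X\ge X(K)$ on the middle piece, and so $\tilde\Delta\le y+1$.

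The two requirements concern the endpoint and the bridge of the middle piece of $B$, which are independent. By Donsker's theorem the rescaled middle piece of $S$ is tight in $C[0,1]$. When it lies in a given compact set, the first requirement has probability $\gg L^{-1/2}$, and by (A3) the second has probability $\gg1$. ∎

### 3.2 Proof of Proposition 3.1 for long intervals

Let $\theta>0$. The Berry–Esseen theorem gives $Q[\psi]\ll\lambda^4L^{-1/2}$.

Averaged over the environment, $i\mapsto V_{N-i}-V_N$ agrees for $i<N$ with a random walk that has drift $\theta$ and exponential moments. Consider the events
$$A_1=\{V_{N-i}-V_N\ge-\varepsilon\lambda/2\ \ \forall i\le K_0\},\qquad A_2=\{V_{N-i}-V_N\ge\theta i/2\ \ \forall\,K_0<i<N\}.$$
The averaged probability of $A_1^c$ tends to zero. That of $A_2^c$ is $O(e^{-c\lambda^2})$, by Chernoff's bound. So by Markov's inequality, whp $Q(A_1)\ge1/2$ and $Q(A_2^c)\le1/L$.

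Condition on the last $K_0$ steps and assume that $A_1$ holds. By (3.1), $V_{N-K_0}-V_N=O(\lambda^2)$. The event
$$A_3=\{V_N-b_N\in[\varepsilon\lambda/2,\varepsilon\lambda]\}$$
then asks $V_{N-K_0}$ to lie in an interval of length $\varepsilon\lambda/2$ at distance $O(\lambda^2)$ from zero. The $Q$-mean of $V_{N-K_0}$ is $s_{N-K_0}-(1+\theta)(N-K_0)=O_{\mathbb P}(\sqrt L)$. By the Berry–Esseen theorem, the conditional probability of $A_3$ is at least
$$\big(\lambda e^{-O_{\mathbb P}(1)}-O(1)\big)L^{-1/2},$$
which whp exceeds $L^{-1/2}$.

On $A_1\cap A_2\cap A_3$ we have $V_j\ge b_j$ for all $j>K_0$. For $j\le K_0$ the same inequality follows from (3.1), since $s_0\ge\theta L$. With (3.3) we obtain $Q[\chi]\gg L^{-1/2}$ whp. ∎

## 4 Large and small prime factors

### 4.1 Large prime factors

**Lemma 4.1.** We have $M(n)=M(n_0n_1)+o_{\mathbb P}(\lambda)$ and $\omega(n)=\omega(n_0n_1)+o(\lambda)$.

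*Proof.* By (2.1), $\Omega(n_2)\le e\sqrt\lambda$. This gives the second claim, and also $M(n)\le M(n_0n_1)+o(\lambda)$.

Let $t^*$ be the smallest maximizer of $|\tau(n_0n_1,\cdot)|$ on $TI$. Whp $n_2$ is squarefree. So it suffices to show that whp $|1+p^{it^*}|\ge1/\lambda$ for all $p\mid n_2$, since the loss is then $O(\sqrt\lambda\ln\lambda)$.

For $t\in TI$ and $X\ge x'$ we claim that
$$\#\{p\le X:|1+p^{it}|<1/\lambda\}\ll\frac X{\lambda\ln X}.\tag{4.1}$$
These primes lie in intervals of length $O(u/(\lambda t))$ around points $u\ll X$, and the points $u$ form a geometric progression of ratio $e^{2\pi/t}$. The intervals with $u\le\sqrt X$ contain $O(\sqrt X)$ primes in total. By the Brun–Titchmarsh inequality, each of the others contains $\ll u/(\lambda t\ln X)$ primes. The sum of the points $u$ is $\ll tX$, and (4.1) follows.

If $n=pk$ with $p>x'$, then $t^*$ is determined by $k$. By (4.1) and (2.1), the number of exceptional $n\le x$ is therefore
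$$\ll\sum_{k\le x/x'}\frac x{k\lambda\ln x'}\ll\frac x{\sqrt\lambda}.\qquad∎$$

### 4.2 Small prime factors

By the Turán–Kubilius inequality, $\Omega(n_0)\le2a$ whp, and we assume this from now on. Define
$$G(t)=e^{-\Lambda_*\omega(n_0)}|\tau(n_0,Tt)|^\beta\le2^{2a\beta}.$$

**Lemma 4.2.** There are constants $C_0$ and $C_*$, independent of $\varepsilon$, such that whp the following hold.

(a) If $\theta=0$, then $\ln G\le C_*\varepsilon\lambda$. If $\theta>0$, then $\int_{I''}G\le\lambda$.

(b) There is a measurable set $J'\subset J$, determined by $n_0$, such that $\zeta=\ln(1/|J'|)$ is admissible and $\ln G\ge\zeta-C_*\varepsilon\lambda$ on $J'$.

*Proof for $\theta=0$.* Part (a) follows from $G\le2^{2a\beta}$. For (b), note that $|\tau(p^\nu,t)|\ge|\sin(\frac{\nu+1}2t\ln p)|$. Hence $\int_J\ln^-|\tau(p^\nu,t)|\,dt$ is bounded uniformly in $p$ and $\nu$. So $\int_J\ln^-G\le Ca$, with $C$ independent of $\varepsilon$. Markov's inequality gives a suitable $J'$ with $|J'|\ge|J|/2$.

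*Proof for $\theta>0$.* Let $H=\lceil\lambda^3\rceil$. We first show that whp
$$\Big|\sum_{p\mid n_0}h_p\ln p\Big|\ge T^{-1/2}\quad\text{for all non-zero integer vectors with }|h_p|\le H.\tag{4.2}$$

Suppose that only primes $p\le e^{\sqrt L}$ have $h_p\ne0$. Then the sum is the logarithm of a ratio of distinct integers, each at most $\exp(2aH\sqrt L)\le T^{1/2}$, so the inequality holds.

A failure of (4.2) therefore means that $n_0=pm$ with $p>e^{\sqrt L}$, where $\ln p$ lies in one of at most $(2H+1)^{2a+1}$ intervals that are determined by $m$ and have length at most $2T^{-1/2}$. We have $\mathbb P(n_0=pm)\le1/(pm)$. By Mertens' theorem the sum of $1/m$ over the possible $m$ is $O(e^a)$. Summing $1/p$ over all integers in the corresponding ranges, we find that the failure probability is
$$\ll e^a(2H+1)^{2a+1}\big(T^{-1/2}+e^{-\sqrt L}\big)=o(1).$$

Next write $G(t)=\prod_{p^\nu\|n_0}w_\nu(Tt\ln p)$, where $w_\nu(u)=e^{-\Lambda_*}|1+\dots+e^{i\nu u}|^\beta$ and $w_1=w$. The variable $\Omega(n)-\omega(n)$ is tight, so we first assume it is bounded. The Fejér means $\tilde w_\nu\ge0$ of degree $H$ then satisfy $|w_\nu-\tilde w_\nu|\le\delta=O(H^{-1/2})$. Hence
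$$\Big|G-\prod\tilde w_\nu\Big|\le\prod(\tilde w_\nu+\delta)-\prod\tilde w_\nu.$$

Both products are exponential polynomials in $t$, with $e^{O(\lambda\ln\lambda)}$ terms and bounded coefficients. By (4.2), their non-constant terms have frequencies of modulus at least $T^{1/2}$. Since $a\delta\to0$, the average of $G$ over a fixed interval is $\prod\int w_\nu+o(1)\asymp1$. Removing the boundedness assumption, we conclude that $\ln\int_{I''}G$ and $\ln\int_JG$ are $O_{\mathbb P}(1)$. This proves (a).

For (b), we have whp $\int_JG\ge1/\lambda$, and also $G\le L^{O(1)}$. By the pigeonhole principle there is $z=O(\lambda)$ such that the set $J'=\{t\in J:e^z\le G(t)<e^{z+1}\}$ satisfies $e^z|J'|\gg\lambda^{-2}$. Then $\zeta=O(\lambda)$, and $\ln G\ge\zeta-O(\ln\lambda)$ on $J'$. ∎

## 5 The size of the maximum

Put $U(t)=V_N(t)-\ln G(t)$. By Lemma 2.1 and (2.2), whp
$$\beta\ln|\tau(n_0n_1,Tt)|=\Lambda_*\omega(n_0n_1)+s_N-U(t)\qquad\text{for all }t.\tag{5.1}$$
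It remains to locate the minimum of $U$.

Let $\eta=\varepsilon/100$. We fix an integer $n_0$ and an environment that satisfy the conclusions of Lemma 4.2 and Proposition 3.1. We take $J'$ and $\zeta$ from Lemma 4.2(b), and we write $q=Q[\chi]$ and $\bar q=Q[\psi]$. All estimates below are uniform in these data.

### 5.1 The upper bound

**Proposition 5.1.** With $P$-probability $1-o(1)$, we have $\min_IU\ge\big(\kappa-(C_*+1)\varepsilon\big)\lambda$.

*Proof for $\theta=0$.* By (E3), the frequencies of $F_j$ are at most $\Xi=\lambda e^{s_j}$. By (E2), $|F_j|\le2^j\le\Xi^2$. So Lemma 2.5 and (2.2) show that, for $y\le s_j-\beta\ln4$,
$$\min_IV_j\le y\quad\Longrightarrow\quad\int_{I'}W_j\,\mathbf 1_{\{V_j\le y+C\}}\gg e^{-y}/\lambda.\tag{5.2}$$
The same holds for the pair $(I',I'')$.

Apply the latter version with $y=-2\lambda$. Since $EW_j\le2$, Markov's inequality and a union bound over $j\le N$ show that, with probability $1-O(\lambda/L)$,
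$$V_j(t)\ge-2\lambda\qquad\text{for all }j\le N\text{ and }t\in I'.$$

Suppose that this holds and that $\min_IV_N\le(\kappa-\varepsilon)\lambda$. Then (5.2) gives
$$\int_{I'}W_N\,\mathbf 1_{\{V_N\le\kappa\lambda,\ \min_jV_j\ge-2\lambda\}}\gg L^{-\kappa+\varepsilon}/\lambda.$$
By (3.1), the indicator is at most $\psi+\mathbf 1_{\{V_{K_1}>s_0+\lambda^4/2\}}$. Lemma 2.3 and (2.6) give $E[W_N(t)\psi(t)]\le2(\bar q+e^{-\lambda^2})$. Together with (3.3), this shows that the integral has mean $O(L^{-\kappa+\eta})$.

By Markov's inequality, $\min_IV_N>(\kappa-\varepsilon)\lambda$ with probability $1-o(1)$. Lemma 4.2(a) completes the proof.

*Proof for $\theta>0$.* Apply Lemma 2.5 to $\tau(n_0,Tt)F_N(t)$, with $\Xi=T\ln x+\lambda e^{s_N}=e^{s_N}L^{o(1)}$. If $\min_{I'}U\le-\lambda$, then $\int_{I''}GW_N\ge L^{1-o(1)}$. This integral has mean at most $2\lambda$. Hence $U>-\lambda$ on $I'$ with probability $1-o(1)$.

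If in addition $\min_IU\le(\frac12-\varepsilon)\lambda$, then Lemma 2.5 gives
$$\int_{I'}GW_N\,\mathbf 1_{\{|U|\le\lambda\}}\ge L^{-1/2+\varepsilon-o(1)}.$$
For fixed $t$ with $G(t)>0$, bound the indicator by $\min\big(1,(\lambda+1-|V_N-\ln G(t)|)_+\big)$. Lemma 2.3, (2.5) and the Berry–Esseen theorem give $E[W_N(t);|U(t)|\le\lambda]\ll\lambda L^{-1/2}$. So the integral has mean $O(\lambda^2L^{-1/2})$, and Markov's inequality completes the proof. ∎

### 5.2 First moment of leading points

Call $t$ a *leading point* if $\Psi(t):=W_N(t)\chi(t)>0$, and put
$$Z=\int_{J'}\Psi(t)\,dt.$$
The computation of $EZ$ also applies to pairs of points that do not resonate.

**Lemma 5.2.** Uniformly in $t\in J$, we have $E\Psi(t)=(1+o(1))q$. Uniformly in $t,t'\in J$ with $R\le s_0/2$, we have $E[\Psi(t)\Psi(t')]=(1+o(1))q^2$.

*Proof.* Let $d\in\{1,2\}$ be the number of points. We apply Lemma 2.3 twice.

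First freeze $\xi_1,\dots,\xi_{K_1}$ and replace the later indices. By (2.5) and (2.6) this costs $O(e^{-\lambda^2})$. It turns each factor $\chi$ into
$$\bar\chi(y_1,\dots,y_{K_1})=Q\big[\chi(y_1,\dots,y_{K_1},Y_{K_1+1},\dots,Y_N)\big].$$

By (3.2) we have $\chi=\chi\psi$, and $\psi$ does not depend on the first $K_1$ variables. Hence $\bar\chi$ is bounded by $\bar q$ and is $\bar q$-Lipschitz in each variable. By (2.5), replacing the first $K_1$ indices therefore costs only $O(\bar q^{\,d}\lambda e^{-s_0/24})$.

The result of the two replacements is $q^d$. Both errors are $o(q^d)$, because $q\ge L^{-\kappa-\eta}$, $\bar q/q\le L^{2\eta}$, $s_0\ge\varepsilon\lambda$ and $4\eta<\varepsilon/24$. ∎

### 5.3 Second moment of leading points

**Lemma 5.3.** We have $EZ^2\le(1+o(1))|J'|^2q^2$.

*Proof.* By Lemma 5.2 it suffices to show that the pairs with $R>s_0/2$ contribute $o(|J'|^2q^2)$.

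Let $k=k(t,t')$ be the number of indices $1\le j\le N$ with $s_j\le r$. If $t'$ is leading, then (2.2) gives $W_k(t')\le\Theta_k$, where $\Theta_0=1$ and $\Theta_k=e^{s_k-b_k+1}$ for $k\ge1$. With (3.2) this yields
$$\Psi(t)\Psi(t')\le\Theta_k\,W_k(t)\,\psi(t)\psi(t')\prod_{j>k}w(t\xi_j)w(t'\xi_j).\tag{5.3}$$
Dropping both factors $\psi$ and using Lemma 2.4(b), we get
$$E[\Psi(t)\Psi(t')]\le L^{o(1)}\Theta_k\Gamma.\tag{5.4}$$
Pairs with a given $k\ge1$ have $r\ge s_k$. So Lemma 2.4(a) gives
$$\iint_{J^2}\Theta_k\Gamma\,\mathbf 1_{\{k(t,t')=k,\ g\ge g_0\}}\ll e^{-b_k-3g_0/4}.\tag{5.5}$$
For $k=0$ the same bound holds with $b_0=0$. We distinguish four ranges.

*1) Strong resonance: $g>\lambda^2$.* By (5.4) and (5.5), these pairs contribute at most $L^{1+o(1)}e^{-3\lambda^2/4}$. This is negligible, because $|J'|q\ge L^{-O(1)}$.

*2) Early separation: $k\le K_0$, $g\le\lambda^2$ and $R>s_0/2$.* Here $R\le s_{K_0+1}+\lambda^2$. We keep both factors $\psi$ in (5.3). By Lemma 2.3 and (2.6), the indices $j>K_1$ contribute a factor of at most $\bar q^{\,2}+e^{-\lambda^2}\ll\bar q^{\,2}$. Treating the other indices as in (5.4), we obtain
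$$E[\Psi(t)\Psi(t')]\le L^{o(1)}\Theta_k\Gamma\bar q^{\,2}.$$
For $k\ge1$ we apply (5.5) with $b_k=s_0/2$. For $k=0$ we apply Lemma 2.4(a), using that $r>s_0/2$ or $g>s_0/2$. The total is at most $L^{o(1)}\bar q^{\,2}e^{-3s_0/8}$.

If $\theta=0$, this is negligible because $|J'|\gg1$ and $4\eta<3\varepsilon/8$. If $\theta>0$, it is negligible because $s_0\ge\theta L$.

*3) Separation in the bulk: $K_0<k<N-K_0$.* Here $e^{-b_k}=|J'|^2L^{-2\kappa-2}$. By (5.4) and (5.5), the contribution is at most $|J'|^2L^{-2\kappa-1+o(1)}$, which is negligible.

*4) Late separation: $k\ge N-K_0$ and $g\le\lambda^2$.* Here $r\ge s_k>g$, so $\Gamma=1$. We keep the factor $\psi(t)$ in (5.3), which involves only indices up to $k$. Lemma 2.3 and (2.6) give $E[W_k(t)\psi(t)]\ll\bar q$. Hence
$$E[\Psi(t)\Psi(t')]\le L^{o(1)}\Theta_k\bar q.$$
The pairs with $t\in J'$ and $r\ge s_k$ have measure at most $2|J'|e^{-s_k}$. Summing over the $K_0+1$ values of $k$, we get at most
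$$L^{o(1)}\bar q\,|J'|e^{-b_N}\le|J'|^2L^{-2\kappa-\varepsilon+\eta+o(1)}.$$
This is negligible because $3\eta<\varepsilon$. ∎

### 5.4 Proof of Theorems 1.1 and 1.2

By Lemmas 5.2 and 5.3 and the Cauchy–Schwarz inequality,
$$P(Z>0)\ge\frac{(EZ)^2}{EZ^2}=1-o(1).$$
If $Z>0$, then $J'$ contains a leading point $t$. At this point $V_N(t)\le\zeta+(\kappa+2\varepsilon)\lambda+1$. By Lemma 4.2(b), it follows that $U(t)\le(\kappa+(C_*+3)\varepsilon)\lambda$.

We combine this with Proposition 5.1, and average over $n_0$ and the environment. This shows that whp
$$\big|\min_IU-\kappa\lambda\big|\le(C_*+3)\varepsilon\lambda.$$
By (5.1), (E1) and Lemma 4.1, we conclude that whp
$$\big|\beta M(n)-(1+\theta)L-\Lambda_*\omega(n)+\kappa\lambda\big|\le(C_*+4)\varepsilon\lambda.$$
Neither the left-hand side nor $C_*$ depends on $\varepsilon$. Since $\varepsilon\in(0,1)$ is arbitrary, both theorems follow. ∎

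## Appendix A: Results on Brownian motion

**(A1) Brownian motion above a Brownian wall** [MM1, Theorem 1.1]. There is a function $\gamma$, with $\gamma(\rho)>\gamma(0)=1/2$ for $\rho\ne0$, such that the following holds. For independent standard Brownian motions $B$ and $\tilde B$, for $y>0$ and for $0\le c_1<c_2\le\infty$, almost surely as $m\to\infty$,
$$\frac{\ln\mathbb P\big(y+B_u\ge\rho\tilde B_u\ \forall u\le m,\ \ B_m-\rho\tilde B_m\in(c_1\sqrt m,c_2\sqrt m)\ \big|\ \tilde B\big)}{\ln m}\longrightarrow-\gamma(\rho).$$

We use two consequences.

- The limit holds in probability without the condition on the endpoint. Indeed, suppose that $B-\rho\tilde B\ge-1$ up to time $m$, and that its increment over $[m,m+1]$ stays above $-1$ and ends above $1$. Then the path stays above $-2$ and is positive at time $m+1$. The conditional probability of the event for the increment is positive, and its law does not depend on $m$.
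- Both limits hold in probability for deterministic $y=m^{o(1)}$. This follows from Brownian scaling, which replaces $(y,m)$ by $(1,m/y^2)$.

**(A2) Strong approximation** [KMT]. Let $X_i$ be i.i.d. centred variables with variance $\varsigma^2$ and exponential moments near zero. They can be coupled with a Brownian motion $B$ so that for every $c>0$ there is $C$ with
$$\mathbb P\Big(\max_{j\le m}\Big|\sum_{i\le j}X_i-\varsigma B_j\Big|>C\ln m\Big)\le m^{-c}\qquad(m\ge2).$$

**(A3) Tubes.** Let $\delta>0$, and let $\mathcal K\subset C[0,1]$ be a compact set of functions vanishing at $0$. The probability that Brownian motion stays within $\delta$ of $f$ is bounded below uniformly in $f\in\mathcal K$. This follows from the support theorem, applied to a finite $\delta/2$-net of $\mathcal K$.

The same argument applies to the Brownian bridge if all $f\in\mathcal K$ vanish at $1$. By Donsker's theorem it also applies to a diffusively rescaled centred walk with finite positive variance and sufficiently many steps.

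## References

[ADH] L.-P. Arguin, G. Dubach and L. Hartung, Maxima of a random model of the Riemann zeta function over intervals of varying length, *Ann. Inst. H. Poincaré Probab. Statist.* 60 (2024).

[B] M. Bramson, Maximal displacement of branching Brownian motion, *Comm. Pure Appl. Math.* 31 (1978).

[CD] J. Černý and A. Drewitz, Quenched invariance principles for the maximal particle in branching random walk in random environment and the parabolic Anderson model, *Ann. Probab.* 48 (2020).

[CG] Cook and Gu, preprint (2026); cited here as described in the introduction of [Lu].

[CZ] N. Cook and O. Zeitouni, Maximum of the characteristic polynomial for a random permutation matrix, *Comm. Pure Appl. Math.* 73 (2020); arXiv:1806.07549.

[DS] A. Drewitz and L. Schmitz, Invariance principles and log-distance of F-KPP fronts in a random medium, arXiv:2102.01047.

[H] R. R. Hall, Sums of imaginary powers of the divisors of integers, *J. London Math. Soc.* (2) 9 (1975).

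[HT] R. R. Hall and G. Tenenbaum, *Divisors*, Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

[K] J. Kubilius, *Probabilistic Methods in the Theory of Numbers*, American Mathematical Society, 1964.

[KMT] J. Komlós, P. Major and G. Tusnády, An approximation of partial sums of independent RV's, and the sample DF. II, *Z. Wahrsch. Verw. Gebiete* 34 (1976).

[Lu] Z. Lu, Spectral extremes under exact cycle conditioning, arXiv:2609.13331.

[MM1] B. Mallein and P. Miłoś, Brownian motion and random walk above quenched random wall, *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018); arXiv:1507.08578.

[MM2] B. Mallein and P. Miłoś, Maximal displacement of a supercritical branching random walk in a time-inhomogeneous random environment, *Stochastic Process. Appl.* 129 (2019); arXiv:1507.08835.
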